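\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb E}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\title{Distributed Vertex Coloring with Optimal Number of Colors\\ in Nearly Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k_\Delta$ be the largest integer $k$ with $(k+1)(k+2)\le\Delta$. For all sufficiently large $\Delta$ and all $c\ge\Delta-k_\Delta+1$, we give \LOCAL{} algorithms that $c$-color a graph of maximum degree $\Delta$, or certify that this is impossible, in $\Ot(\log\log n)$ randomized rounds and in $\Ot(\log n)$ deterministic rounds. The previous bounds, due to Flin, Halld\'orsson, Jakob and Maus, were $\Ot(\log^4\log n)$ and $\Ot(\log^2 n)$. The new bounds match the $\Omega(\log\log n)$ and $\Omega(\log n)$ lower bounds up to lower-order factors.

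The result is new even for $c=\Delta+1$. As part of the proof, we solve $(\deg+1)$-list coloring deterministically in $O(\log n\cdot\log^3\log n)$ rounds, improving on the $\Ot(\log^{5/3}n)$ bound of Ghaffari and Grunau.
\end{abstract}

\section{Introduction}

A $c$-coloring of a graph labels its vertices with $1,\dots,c$ so that no edge has equal labels at its ends. If the maximum degree is $\Delta$, then $\Delta+1$ colors always suffice. With fewer colors a solution may not exist, and a partial solution may be impossible to complete even when one does.

\paragraph{Distributed Graph Coloring.}
In Linial's \LOCAL{} model \cite{Lin92}, the $n$ vertices are processors with unique identifiers. In each round they exchange messages of any size with their neighbors, and only rounds are counted. The standard coloring problems in this model are $(\Delta+1)$-coloring and $(\deg+1)$-list coloring, in which each vertex chooses from a list longer than its degree. For both, the best known bounds in terms of $n$ are $\Ot(\log^{5/3}n)$ deterministic rounds and $\Ot(\log^{5/3}\log n)$ randomized rounds \cite{GG24,HKNT22}. Here $\Ot(f)$ stands for $f\cdot\poly(\log f)$.

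\paragraph{Coloring with Fewer Colors.}
Let $k_\Delta\approx\sqrt\Delta$ be the largest $k$ with $(k+1)(k+2)\le\Delta$. Molloy and Reed \cite{MR14} proved that, for large $\Delta$ and $c\ge\Delta-k_\Delta+1$, every obstruction to $c$-colorability is local. Bamas and Esperet \cite{BE19} obtained a polylogarithmic-round algorithm in this range. They also showed that, for infinitely many $\Delta$, one color less forces $\Omega(n/\Delta)$ rounds. Flin, Halld\'orsson, Jakob and Maus \cite{FHJM26} reduced the running time to $\Ot(\log^4\log n)$ randomized and $\Ot(\log^2n)$ deterministic rounds.

For $c\le\Delta$, the problem needs $\Omega(\log_\Delta\log n)$ randomized and $\Omega(\log_\Delta n)$ deterministic rounds, already on trees \cite{BFH16,CKP19}. This leaves a polynomial gap in both settings.
\begin{quote}
\emph{Can the lower bounds be attained, for all degrees and down to $\Delta-k_\Delta+1$ colors?}
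\end{quote}

\paragraph{Our Results.}
Up to lower-order factors, they can.

\begin{theorem}\label{thm:rand}
There is a constant $\Delta_0$ such that, for all $\Delta\ge\Delta_0$ and $c\ge\Delta-k_\Delta+1$, a randomized \LOCAL{} algorithm does the following in $\Ot(\log\log n)$ rounds with high probability. Given an $n$-vertex graph $G$ of maximum degree $\Delta$, it either $c$-colors $G$, or has some vertex output a subgraph within distance two of itself that is not $c$-colorable.
\end{theorem}

\begin{theorem}\label{thm:det}
The task of Theorem~\ref{thm:rand} can be solved deterministically in $\Ot(\log n)$ rounds.
\end{theorem}

The hidden factors do not depend on $\Delta$ or $c$. As functions of $n$, the two complexities are therefore $\widetilde\Theta(\log\log n)$ and $\widetilde\Theta(\log n)$. The same holds for each fixed $\Delta\ge\Delta_0$ and each $c\le\Delta$ in the range. Theorem~\ref{thm:det} also passes the $\log^2n$ barrier discussed in \cite{FHJM26}.

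Both theorems include $(\Delta+1)$-coloring, so they require progress on that problem too.

\begin{theorem}\label{thm:list}
The $(\deg+1)$-list coloring problem can be solved deterministically in $O(\log n\cdot\log^3\log n)$ rounds, and with high probability in $O(\log\log n\cdot\log^3\log\log n)$ rounds.
\end{theorem}

We do not remove the lower-order factors, and we do not claim optimality for every joint range of $n$ and $\Delta$. In particular, for $\Delta\ge\log^{50}n$ the randomized $O(\log^*n)$-round algorithm of \cite{FHJM26} remains faster. Our algorithms use exhaustive local search, as the model permits.

\subsection{Further Background on Distributed Graph Coloring}

\paragraph{Greedy problems.}
Rozho\v n and Ghaffari \cite{RG20} gave the first deterministic polylogarithmic algorithm for $(\Delta+1)$-coloring. Local rounding then led to $O(\log^2\Delta\cdot\log n)$ rounds \cite{GK21} and to the bound of \cite{GG24}. A lower bound of $\Omega(\sqrt{\log n/\log\log n})$ appears in \cite{LB26}, and \cite{FK26} gives a recent account of the area. Brandt, Latypov and Schneider \cite{BLS26} solved maximal matching in $\Ot(\log n)$ deterministic rounds by fixing pseudorandom preference lists in advance. Their method for fixing such lists is an essential ingredient of Theorem~\ref{thm:list}.

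\paragraph{Non-greedy problems and the Lov\'asz Local Lemma.}
Bourreau, Brandt and Nolin \cite{BBN26} reduce $\Delta$-coloring to maximal independent set. Below $\Delta$ colors, the algorithms of \cite{BE19,FHJM26} solve a sequence of instances of the Lov\'asz Local Lemma (LLL). General LLL instances with a polynomial criterion can now be solved in $\poly(\log\log n)$ rounds \cite{FGHMN26}, which does not give the exponent one sought here.

\subsection{The Challenges and Our Technical Contributions}

The running time in \cite{FHJM26} comes from $\Theta(\log\Delta)$ successive coloring steps, each of which calls a general LLL solver to keep the uncolored cliques colorable. Even without these calls, the complexity of list coloring would remain. We address these costs as follows.
\begin{enumerate}
\item \textbf{A reduction with constantly many steps.} We reduce $c$-coloring to two list coloring instances and $O(1)$ sampling problems. The list colorings may be arbitrary.
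\item \textbf{Sparsifying all future lists at once.} After $O(\log n)$ rounds of preprocessing, each vertex can shrink any list it may later hold to polylogarithmic size, without communication.
\item \textbf{Sampling in nearly logarithmic time.} Our sampling problems tolerate an error that is a small power of $\Delta$. We use this tolerance to solve them in $\Ot(\log n)$ deterministic rounds at every degree.
\end{enumerate}

\subsection{Organization of the Paper}

Section~\ref{sec:overview} outlines the ideas and Section~\ref{sec:prelim} collects tools. Section~\ref{sec:top} proves Theorems~\ref{thm:rand} and~\ref{thm:det} from the subroutines. These are treated in Sections~\ref{sec:list} (list coloring), \ref{sec:slack} (slack), \ref{sec:cores} (cores) and~\ref{sec:sampling} (sampling).

\section{Technical Overview}\label{sec:overview}

\paragraph{Dense parts first.}
As in \cite{MR14}, we contract the color classes of a $c$-coloring of each dense part. Unlike \cite{MR14,FHJM26}, we color most of the resulting clique \emph{before} its surroundings. Only the classes of size at least three, which may have nearly $\Delta$ outside neighbors, have to wait. They later choose colors while ignoring the small classes of their own clique. The few classes that they displace are repaired by swaps, using reserved colors that nobody else has taken.

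\paragraph{Menus.}
Local rounding colors a constant fraction of the vertices in $\poly(\log\log n)$ rounds if lists have polylogarithmic size and few conflicts. Random sublists have these properties, as in palette sparsification \cite{ACK19}, but the lists change in every iteration. We therefore give each vertex a random family of short sublists, just dense enough that every possible list contains one. (Preselected sublists also appear in \cite{MT20}.) There are too many ways to choose from these families for a direct union bound. However, a small sample of the vertices already reveals which colors are congested around each vertex, so it suffices to enumerate the choices of the sample. This step is in the spirit of the container method \cite{KW82}.

\paragraph{Sampling.}
For large degrees, we repeatedly double or halve each sampling probability. A constraint can then be ruined only by many unlucky steps, so $O(\log\Delta)$ rounding steps of constant accuracy satisfy all but a $1/\poly(\Delta)$ fraction of the constraints. For small degrees, we choose random bits deterministically so that the unsolved region has small balls, and finish with a general LLL solver.

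\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $\Delta$ and $n$ are assumed large. The parameter $n$ need only be an upper bound on the size of a connected component. Our deterministic algorithms accept identifiers of up to $n$ bits, so they apply directly to the polylogarithmic-size components left by a randomized step. Auxiliary objects are simulated by nearby vertices with constant overhead, and we enlarge $n$ polynomially to count them.

A task is \emph{fast} if it can be solved both in $\Ot(\log n)$ deterministic rounds and, with high probability (w.h.p.), in $\Ot(\log\log n)$ rounds. We use Chernoff bounds and the following results, of which the first three are deterministic.
\begin{enumerate}[label=(F\arabic*)]
\item A graph of maximum degree $d$ can be $O(d^2)$-colored in $O(\log^*n)$ rounds \cite{Lin92}.
\item Given nonnegative edge weights and $\varepsilon>0$, one can assign $O(\varepsilon^{-2})$ colors to the vertices in $O(\log^*n)$ rounds so that monochromatic edges carry at most an $\varepsilon$ fraction of the weight \cite{Kuh09,KS18}.
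\item An LLL instance with at most $n$ events, identifiers in $[n]$, dependency degree at most $d$ (where $d\ge3$) and event probabilities at most $d^{-10}$ can be solved in $\poly(\log n)$ rounds \cite{GHK18,RG20}.
\item In a $(\deg+1)$-list coloring instance, all vertices of degree $\Omega(\log^7n)$ can be colored in $O(\log^*n)$ rounds w.h.p.\ \cite{HKNT22}.
\end{enumerate}

The next lemma is the basic step of local rounding \cite{GK21}. Variables that occur in a common term are assumed able to communicate.

\begin{lemma}[Rounding]\label{lem:round}
Let $\Psi=\sum_i\Psi_i$ be a function of independent finite random variables, where each $\Psi_i$ depends on at most six variables and $|\Psi_i|\le m_i$. In $O(\varepsilon^{-2}+\log^*n)$ deterministic rounds, one can fix the variables so that $\Psi\le\E\Psi+\varepsilon\sum_im_i$.
\end{lemma}
\begin{proof}
Give each pair of variables the total $m_i$ of the terms containing both. These weights sum to at most $15\sum_i m_i$. Apply (F2) with $\varepsilon/30$, and discard each term containing two variables of one color. The discarded terms exceed their expectation by at most $\varepsilon\sum_im_i$ in total. Now process the colors in turn. Variables of one color occur in disjoint sets of retained terms, so they can be fixed simultaneously without increasing the conditional expectation of the retained sum.
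\end{proof}

We also need the usual counting behind shattering \cite{Bec91,BEPS16}. An \emph{$N$-chain} in a graph $\Gamma$ is an independent set of size $N$ that is connected in the power graph $\Gamma^7$.

\begin{lemma}\label{lem:chain}
Let $\Gamma$ have at most $n$ vertices and maximum degree at most $D^3$, with $D$ large. It has at most $nD^{23N}$ $N$-chains. Suppose some vertices are marked, and $U$ is a connected set of at least $ND^{10}$ vertices, each within distance two of a marked vertex. Then some $N$-chain consists of marked vertices within distance two of $U$.
\end{lemma}
\begin{proof}
The graph $\Gamma^7$ has degree at most $D^{22}$, so each vertex lies in at most $(eD^{22})^N$ of its connected $N$-sets. Let $I$ be a maximal independent set among the marked vertices within distance two of $U$. Every vertex of $U$ is within distance three of $I$. Hence $|I|\ge N$, and $I$ is connected in $\Gamma^7$ because $U$ is connected. Take a connected $N$-subset of $I$.
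\end{proof}

\section{Top-Level Algorithm and Proofs of Theorems~\ref{thm:rand} and~\ref{thm:det}}\label{sec:top}

Theorem~\ref{thm:list} covers $c>\Delta$. So let $c=\Delta-k$, where $k\ge0$ and $(k+2)(k+3)\le\Delta$. By attaching simulated leaves, we may assume that every vertex has degree $\Delta$ or $1$. Put
\[
d_1=\Delta^{0.85},\qquad d_2=\Delta^{0.96},\qquad d_3=\Delta^{0.98},\qquad
\lambda=\Delta^{10^{-5}},\qquad \mu=\lceil\lambda^{100}\rceil=\lceil\Delta^{0.001}\rceil .
\]
Divide the colors into $q=\lceil\Delta^{0.9}\rceil$ \emph{special} colors, $z=k+1$ \emph{reserved} colors, and $s=c-q-z$ \emph{ordinary} colors.

\subsection{Graph Decomposition}

We start from Reed's dense decomposition \cite{Ree98}.

\begin{lemma}[{\cite[Section 2.4]{BE19}}]\label{lem:reed}
In $O(1)$ rounds one can compute disjoint \emph{dense sets} with the following properties. Each dense set $X$ has between $\Delta-8d_1$ and $\Delta+4d_1$ vertices, and at most $8d_1\Delta$ edges leave it. A vertex belongs to $X$ if and only if it has at least $3\Delta/4$ neighbors in $X$. The neighborhood of a vertex outside all dense sets spans at most $\binom\Delta2-d_1\Delta$ edges.
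\end{lemma}

Dense sets have diameter at most two. The \emph{core} $K$ of $X$ consists of the vertices of $X$ with at most $d_3$ neighbors outside $X$. Vertices in no core are \emph{free}. Thus $|X\setminus K|\le8\Delta^{0.87}$, at most $9\Delta^{1.87}$ edges leave $K$, and every free vertex has fewer than $\Delta-d_3$ neighbors in $X$.

If some core is not $c$-colorable, it is the required certificate. Assume from now on that this does not happen. We partition each core $K$ into exactly $c$ independent sets, called \emph{cells}. If $|K|\le c$, we use singletons and $c-|K|$ distinct empty cells. Otherwise we take a partition into $c$ nonempty independent sets with the fewest singletons. A cell is \emph{big} if it has at least three vertices, and \emph{small} otherwise. The exact threshold on $c$ enters through the following bound.

\begin{lemma}\label{lem:big}
Let $K$ have $j\ge1$ big cells, and let $B$ be one of them. Then $j\le z$, and at most $(k+1)(k+2)-(j-1)$ edges join $B$ to vertices outside $K$.
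\end{lemma}
\begin{proof}
Let $Y$ be the set of vertices in singleton cells. There are at most $|K|-c\le5d_1$ other cells. Let $w$ be any vertex of a big cell. Each exchange below would keep $c$ nonempty cells and reduce the number of singletons, so it is impossible.

First, $w$ is adjacent to all of $Y$, since otherwise it could join a singleton. Second, $Y$ is a clique, since otherwise we could merge two singletons and split off $\{w\}$. Call a two-vertex cell \emph{full} if each of its vertices misses at most one vertex of $Y$. Consider a cell $\{a,b\}$ that is not full, where $b$ misses at least two vertices of $Y$. Then $a$ is adjacent to $w$, since otherwise we could form $\{a,w\}$ and $\{b,y\}$ for some $y\in Y$. Also $a$ is adjacent to all of $Y$, since otherwise we could form $\{a,y'\}$, $\{b,y\}$ and $\{w\}$ for distinct $y,y'\in Y$.

Let $p$ be the number of full cells. Since $|Y|>2p$, some $y\in Y$ is adjacent to all vertices of all full cells. Counting its neighbors gives
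\[
c-1+p+\sum_{B'\text{ big}}(|B'|-1)\le\Delta=c+k .
\]
So $2j\le k+1$, and $|B|\le k+2-h-(j-1)$, where $h=p+j-1$. Each vertex of $B$ has a neighbor in every cell that is neither big nor full. It therefore has at most $\Delta-(c-j-p)=k+1+h$ neighbors outside $K$. Finally,
\[
|B|(k+1+h)+(j-1)\le(k+2-h)(k+1+h)=(k+1)(k+2)+h-h^2\le(k+1)(k+2).\qedhere
\]
\end{proof}

A \emph{node} is a cell or a free vertex, and a \emph{small node} is a small cell or a free vertex. Two nodes are \emph{joined} if an edge of $G$ runs between them. An \emph{outside neighbor} of a cell is a node joined to it that is not a cell of the same core. A small cell has at most $3d_3$ outside neighbors, of which at most $2d_3$ are cells. A partial coloring of nodes is \emph{proper} if joined nodes, and cells of one core, have different colors. A free vertex is \emph{needy} if it has degree $\Delta$ and at most $2k+1$ neighbors in big cells.

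\subsection{The Sampling Primitives}

The next lemma concerns a set $E$ of \emph{elements}, constraints on them, and possibly a \emph{conflict graph} on $E$. We assume that the sizes of constraints, the number of constraints involving any element, and all numerical data are at most $\Delta^{O(1)}$. Elements that conflict or share a constraint must be within $O(1)$ hops in the network. These assumptions hold in all our applications. A \emph{weight} is a map $\omega:E\to\mathbb Z_{\ge0}$, regarded as a constraint on its support, and $\omega(S)=\sum_{e\in S}\omega(e)$.

\begin{lemma}[Sampling]\label{lem:tools}
The following tasks are fast.
\begin{enumerate}[label=(\alph*)]
\item Given an integer $r\ge1$, sets $A\subseteq E$ and weights $\omega$, find $S\subseteq E$ with $|A\cap S|\ge\lfloor|A|/r\rfloor$ for each $A$ and, for each $\omega$,
\begin{equation}\label{eq:weight}
\omega(S)\le\lambda\bigl(\omega(E)/r+\max\omega\bigr).
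\end{equation}
\item Given a conflict graph of degree at most $4\lambda$, and families that each consist of $\mu$ disjoint non-conflicting pairs, find an independent set that includes a pair from each family.
\item Given a conflict graph of degree at most $r$, disjoint parts of size at least $r\mu$, and weights $\omega$, find an independent set $S$ that consists of one element from each part and satisfies \eqref{eq:weight}.
\end{enumerate}
\end{lemma}

\subsection{Full Algorithm}

The algorithm uses three further subroutines, proved in Sections~\ref{sec:slack} and~\ref{sec:cores}.

\begin{lemma}[Slack]\label{lem:slack}
It is fast to properly color some small nodes with special colors so that every core uses every special color, and every needy vertex has $2k+2$ colors that each appear at least twice among its neighbors.
\end{lemma}

\begin{lemma}[Cores]\label{lem:cores}
Given such a coloring and $s$ uncolored small cells in every core, it is fast to extend the coloring properly to these cells with the ordinary colors.
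\end{lemma}

For the third subroutine, consider a partial coloring of nodes in which cells of one core have different colors. Some colored small cells are declared \emph{defective}, so that any two joined nodes of equal color include a defective one. A \emph{partner} of a defective cell $y$ is a colored, non-defective small cell $y'$ of the same core such that neither of $y,y'$ has a non-defective outside neighbor with the color of the other.

\begin{lemma}[Swaps]\label{lem:swap}
Suppose every core has at most $\Delta^{0.99}$ defective cells, and each is given a set of at least $\Delta/2$ partners. It is fast to choose distinct partners from these sets so that swapping the colors of all chosen pairs makes the coloring proper.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:rand} and~\ref{thm:det}]
After computing the cells in $O(1)$ rounds, we perform five fast steps.

\paragraph{Step 1: Slack.} Apply Lemma~\ref{lem:slack}.

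\paragraph{Step 2: Small cells.} In a core with $j$ big cells, set aside $z-j$ uncolored small cells. Exactly $c-j-q-(z-j)=s$ uncolored small cells remain. Color them by Lemma~\ref{lem:cores}. Every non-reserved color now appears on exactly one small cell of each core.

\paragraph{Step 3: Free vertices.} Give each uncolored free vertex the list of non-reserved colors absent from its neighborhood. There are $c-z=\Delta-2k-1$ non-reserved colors. A needy vertex sees $2k+2$ repeated colors. Any other free vertex is a leaf or has at least $2k+2$ neighbors in big cells, which are uncolored. In each case the list is longer than the number of uncolored free neighbors. Apply Theorem~\ref{thm:list}.

\paragraph{Step 4: Big cells.} Give each big cell the list of non-reserved colors absent from its outside neighbors. Two big cells must differ if they are joined or lie in one core. This is a $(\deg+1)$-list coloring instance, by Lemma~\ref{lem:big} and
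\[
c-z\ge(k+2)(k+3)-2k-1>(k+1)(k+2).
\]
Apply Theorem~\ref{thm:list} again.

\paragraph{Step 5: Repair.} In a core with $j$ big cells, exactly $j$ small cells now share a color with one of them. Give these cells and the $z-j$ cells set aside the $z$ reserved colors, one each, and declare them defective. The colors within each core are now distinct, and the non-defective nodes are properly colored. No non-defective node has a reserved color. Hence each defective cell has at least $c-j-z-3d_3\ge\Delta/2$ partners. Lemma~\ref{lem:swap} yields a proper coloring of all nodes, and thus a $c$-coloring of $G$.
\end{proof}

\section{List Coloring in Nearly Logarithmic Time}\label{sec:list}

This section proves Theorem~\ref{thm:list}; here $G$ is an arbitrary graph. Truncate each initial list $L_0(v)$ to at most $n$ colors, and identify it with an initial segment of $[n]$ by sorting. An instance is described by the identifiers, the edges, and the pattern of equalities between list entries. There are fewer than $2^{n^3}$ such descriptions. Put
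\[
b=\lceil\log n\rceil,\qquad P=b^6,\qquad \kappa=1000 .
\]

\subsection{Random Menus}

A \emph{scale} is a power of two $\ell$ with $2P\le\ell\le n$. A \emph{menu} consists of a family $\mathcal M^\ell$ of $P$-subsets of $[n]$ for each scale, such that every $\ell$-subset of $[n]$ includes a member of $\mathcal M^\ell$. Put each $P$-set into $\mathcal M^\ell$ independently with probability $n^2/\binom\ell P\le1$. A given $\ell$-set includes no member with probability at most $e^{-n^2}$, so we obtain a menu with probability at least $1/2$. A \emph{random menu} is the outcome conditioned on this event. For each $P$-set $T$, it satisfies
\begin{equation}\label{eq:menu}
\Pr[T\in\mathcal M^\ell]\le2n^2\Big/\binom\ell P\le2n^2\,P!\,(2/\ell)^P .
\end{equation}

Let $C$ be a nonempty vertex set, and suppose each $u\in C$ picks a set $T(u)\subseteq L_0(u)$ of at most $2P$ colors. The \emph{load} of a color $x$ at $v$ is the number of neighbors $u\in C$ of $v$ with $x\in T(u)$. Call $v\in C$ \emph{crowded} if, for every $1\le i\le|T(v)|$, the $i$-th smallest load at $v$ among the colors of $T(v)$ exceeds $\kappa i$.

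Menus $(\mathcal M_v)_{v\in C}$ \emph{fail on $C$} if the sets $T(u)$ can be picked so that at least $|C|/4$ vertices $v$ are crowded and have $T(v)\in\mathcal M_v^{\ell}$ for some scale $\ell>\deg_{G[C]}(v)/2$. This event depends only on the instance induced by $C$ and on the menus of $C$.

\begin{lemma}\label{lem:fail}
Independent random menus fail on $C$ with probability at most $n^{-6|C|}$.
\end{lemma}
\begin{proof}
Suppose they fail. Let $B$ be the set of at least $|C|/4$ crowded vertices from the definition, with scales $\ell_v$. Put $\sigma=b^{-2}$. There is a set $S\subseteq C$ such that
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $|S|\le2\sigma|C|$;
\item each $v\in B$ has at most $4\sigma\ell_v$ neighbors in $S$;
\item if $v\in B$ and $x\in T(v)$ has load $h\ge b^4$ at $v$, then $S$ contributes at least $\sigma h/2$ to this load.
\end{enumerate}
Indeed, sample each vertex with probability $\sigma$. Then (i) holds with probability at least $1/2$, and each of the at most $2n^2$ conditions in (ii) and (iii) fails with probability at most $e^{-b^2/8}$.

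The \emph{record} of the failure consists of $S$, the sets $T(u)$ for $u\in S$, the set $B$, and its scales. The number of possible records is at most
\[
2^{|C|}\cdot(n+1)^{2P\cdot2\sigma|C|}\cdot(b+1)^{|C|}\le2^{6b^5|C|}.
\]

Fix a record and $v\in B$, and write $\ell=\ell_v$. Let $h_S(x)$ be the contribution of $S$ to the load of $x$ at $v$. The record determines the function
\[
\pi(x)=\frac1{2n}+\frac{h_S(x)}{16\sigma\ell P}\qquad(x\in L_0(v)),
\]
and $\sum_x\pi(x)\le1$ by (ii). For $i>b^4$, the color with the $i$-th smallest load in $T(v)$ has $\pi(x)\ge\kappa i/(32\ell P)$, by (iii) and crowdedness. For the other colors we use $\pi(x)\ge1/(2n)$. Since $\kappa i/(32\ell P)\le1$ for all $i\le P$, and $P!\ge(P/e)^P$,
\begin{equation}\label{eq:heavy}
\prod_{x\in T(v)}\pi(x)\ge(2n)^{-b^4}\Bigl(\frac{\kappa}{32e\ell}\Bigr)^P .
\end{equation}
The sum of $\prod_{x\in T}\pi(x)$ over all $P$-subsets $T$ of $L_0(v)$ is at most $1/P!$. So at most $(2n)^{b^4}(32e\ell/\kappa)^P/P!$ sets satisfy \eqref{eq:heavy}, and they are determined by the record. By \eqref{eq:menu}, $\mathcal M_v^\ell$ contains one of them with probability at most
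\[
2n^2(2n)^{b^4}(64e/\kappa)^P\le2^{-P}.
\]
For a fixed record these events are independent over $v\in B$. The failure probability is thus at most $2^{6b^5|C|-b^6|C|/4}\le n^{-6|C|}$.
\end{proof}

\subsection{Choosing the Menus Deterministically}

The next proof is the universal-table argument of Brandt, Latypov and Schneider \cite{BLS26}, applied to menus.

\begin{lemma}\label{lem:table}
In $O(R)$ deterministic rounds, the vertices can choose menus that do not fail on any set contained in a ball of radius $R$.
\end{lemma}
\begin{proof}
Give each possible identifier a table of $n^4$ independent random menus, and fix an instance. A \emph{selection} consists of a nonempty vertex set $C$ and one table position for each vertex of $C$. It fails if the selected menus fail on $C$. By Lemma~\ref{lem:fail}, the expected number of failing selections is at most $\sum_{j\ge1}n^{5j}n^{-6j}\le1/2$. Selections with no common table position fail independently. Hence $n^3$ pairwise disjoint failing selections exist with probability at most $2^{-n^3}$. By a union bound, there are tables for which this happens in no instance. All vertices compute the same such tables.

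Each vertex now collects the instance induced by its radius-$R$ ball, finds a maximal disjoint collection of failing selections in it, and bans the positions they use. Every failing selection inside that ball uses a banned position. Each ball bans fewer than $n^3$ positions of any table, so every vertex has a position that no ball bans. It takes the menu stored there.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:list}}

\paragraph{Deterministic algorithm.}
Apply Lemma~\ref{lem:table} once, with a sufficiently large $R=O(\log n)$. We show how to color a constant fraction of the set $U$ of uncolored vertices in $O(\log^3\log n)$ rounds. Then $O(\log n)$ iterations finish the coloring.

Let $L(v)$ be the current list of $v\in U$, so that $|L(v)|>\deg_{G[U]}(v)$. If $|L(v)|<2P$, put $T(v)=L(v)$; such a vertex is not crowded in $U$. Otherwise take the scale with $\ell\le|L(v)|<2\ell$, and pick $T(v)\in\mathcal M_v^\ell$ with $T(v)\subseteq L(v)$.

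We claim that at most half of $U$ is crowded. There are sets $C_1,C_2,\ldots\subseteq U$ at pairwise distance at least three that cover three quarters of $U$, each lying in a ball of radius $R-1$. To construct them, grow a ball around a remaining vertex two layers at a time, for as long as this multiplies the number of remaining vertices in it by more than $4/3$. Keep the remaining vertices of the ball, discard those of the next two layers, and repeat. The sets $C_i'=N[C_i]\cap U$ are disjoint, and a vertex of $C_i$ has the same loads in $C_i'$ as in $U$. Since the menus do not fail on $C_i'$, fewer than $|C_i'|/4$ vertices of $C_i$ are crowded. Summing over $i$ and adding the uncovered vertices proves the claim.

Let $U'$ be the set of uncrowded vertices. Each $v\in U'$ has a nonempty set $T'(v)\subseteq T(v)$ whose size is a power of two and whose colors have load at most $2\kappa|T'(v)|$. Charging each edge to an end with the smaller set gives
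\[
\Psi:=\sum_{uv\in E(G[U'])}\frac{|T'(u)\cap T'(v)|}{|T'(u)|\,|T'(v)|}\le2\kappa|U'| .
\]
Let each vertex with $|T'(v)|>1$ split its set into two halves and keep a random one. This preserves $\Psi$ in expectation and multiplies each term by at most four. By Lemma~\ref{lem:round} with $\varepsilon=1/\log P$, the halves can be chosen in $O(\log^2P)$ rounds so that $\Psi$ grows by a factor of at most $1+4/\log P$.

After at most $\log(2P)$ such steps, every vertex of $U'$ holds one color, and there are $\Psi=O(|U'|)$ monochromatic edges. Thus half of $U'$ lies on at most a fixed constant number of them. Using (F1), compute a maximal independent set in the graph of monochromatic edges on these vertices. Its $\Omega(|U|)$ members keep their colors.

\paragraph{Randomized algorithm.}
After (F4), the uncolored graph has degree at most $D=\Theta(\log^7n)$. Let $\Gamma$ be its square. In a trial, each uncolored vertex proposes a uniform available color with probability $1/2$, and keeps it if no neighbor proposes the same color. Whatever the history, a vertex succeeds with probability at least $1/4$, and the members of an independent set of $\Gamma$ succeed independently. After $O(\log D)$ trials, an $N$-chain is therefore entirely uncolored with probability at most $D^{-30N}$. By Lemma~\ref{lem:chain} with $N=\Theta(\log n)$, all uncolored components have size $\poly(\log n)$ w.h.p. Run the deterministic algorithm on them. \qed

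\section{Generating Slack}\label{sec:slack}

This section proves Lemma~\ref{lem:slack}. A small node outside a core $K$ is \emph{heavy} for $K$ if it has at least $d_2$ edges to $K$. At most $9\Delta^{0.91}$ nodes are heavy for a given core, and a node is heavy for at most $\Delta^{0.04}$ cores.

Let $F$ be the graph on small nodes in which two nodes are adjacent if they are joined, are cells of one core, or are heavy for a common core. The last rule is borrowed from \cite{MR14}. It adds at most $9\Delta^{0.95}=o(d_2)$ edges at any node, so $F$ has degree at most $2\Delta$. A cell in a dense set $X$ is \emph{quiet} if fewer than $d_2$ of its edges leave $X$. All but $8\Delta^{0.89}$ cells of a core are quiet.

For a needy vertex $v$, let $N_v$ be the set of small nodes containing a neighbor of $v$.

\begin{lemma}\label{lem:anti}
There is a set $W_v\subseteq N_v$ of at least $d_1/5$ nodes, each of which is non-adjacent in $F$ to at least $d_1/5$ other nodes of $N_v$.
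\end{lemma}
\begin{proof}
Only $O(\sqrt\Delta)$ neighbors of $v$ lie in big cells, and a small node has at most two vertices.

Suppose first that $v$ lies in a dense set $X$. Then $N_v$ contains at least $\Delta/3$ quiet cells of its core. As $v$ is free, $N_v$ also contains at least $d_3/3$ nodes outside $X$. Each of these cells is $F$-adjacent to at most $2d_2$ of these nodes, so the cells form $W_v$.

Suppose next that $v$ lies in no dense set and has more than $d_1/2$ neighbors in cores. Then $N_v$ contains at least $d_1/5$ cells. Consider one of them, in a dense set $X$. The vertex $v$ has more than $\Delta/4$ neighbors outside $X$, which give at least $\Delta/9$ nodes of $N_v$. The cell is $F$-adjacent to at most $3d_3$ of them. Again the cells form $W_v$.

Finally, suppose that $v$ lies in no dense set and has at most $d_1/2$ neighbors in cores. A heavy free neighbor of $v$ has at least $d_2-d_1/2$ neighbors outside $N(v)$. It is therefore non-adjacent in $F$ to at least $d_2/2$ free neighbors of $v$. If there are at least $d_1/4$ heavy free neighbors, we are done. Otherwise remove them, and all core vertices, from $N(v)$. By Lemma~\ref{lem:reed}, at least $d_1\Delta/4$ non-edges remain, and they are non-edges of $F$. They span at most $\Delta$ vertices, so at least $d_1/4$ vertices each lie on at least $d_1/4$ of them.
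\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slack}]
The elements are the pairs $(w,x)$ of a small node and a special color. Two elements conflict if they have the same node, or have the same color and $F$-adjacent nodes. The conflict degree is at most $r=3\Delta$. We use three kinds of weights:
\begin{itemize}[itemsep=0pt]
\item the indicator of the conflict neighborhood of each element;
\item the indicator of $N_v\times\{x\}$, for each needy $v$ and special $x$;
\item for each core $K$ and special $x$, the weight $\omega_{K,x}$ that gives $(w,x)$ the number of edges between $w$ and $K$ when $w$ is outside $K$ and not heavy for it, and is zero elsewhere.
\end{itemize}
For the first two kinds, the right side of \eqref{eq:weight} is at most $2\lambda$. For the third, it is at most $2\lambda d_2$.

\paragraph{Repeating colors.}
Apply Lemma~\ref{lem:tools}(a) with these weights and the sets $W_v\times[q]$, obtaining $S_1$. For each needy $v$, it contains $\Omega(qd_1/r)=\Omega(\Delta^{0.75})$ elements of $W_v\times[q]$, at most $2\lambda$ of each color. So for $\Omega(\Delta^{0.75}/\lambda)$ colors $x$ we can fix $w_{v,x}\in W_v$ with $(w_{v,x},x)\in S_1$.

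Let $A_v$ consist of the elements $(w,x)$ where $x$ is one of these colors and $w\in N_v$ is distinct from $w_{v,x}$ and not $F$-adjacent to it. By Lemma~\ref{lem:anti}, $|A_v|=\Omega(\Delta^{1.6}/\lambda)$. Apply Lemma~\ref{lem:tools}(a) to the sets $A_v$ with the same weights, obtaining $S_2$. The set $A_v\cap S_2$ involves $\Omega(\Delta^{0.6}/\lambda^2)\ge(2k+2)\mu$ colors. Each of them gives a non-conflicting pair of elements of $S_1\cup S_2$ with that color and with nodes in $N_v$. Form $2k+2$ families of $\mu$ such pairs, using every color at most once.

The conflict degree within $S_1\cup S_2$ is at most $4\lambda$, so Lemma~\ref{lem:tools}(b) applies. Its output is a proper partial coloring of $F$ in which every needy vertex has $2k+2$ repeated colors.

\paragraph{Placing the missing special colors.}
Suppose the special color $x$ is missing from the core $K$. At most one node of color $x$ is heavy for $K$, and at least $d_3-k$ cells of $K$ are not joined to it. The other nodes of color $x$ are joined to at most $\omega_{K,x}(S_1\cup S_2)\le4\lambda d_2$ cells of $K$. At most $z+q+8\Delta^{0.89}$ cells are big, colored or not quiet. Hence at least $d_3/2$ uncolored quiet small cells of $K$ can take $x$.

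These options form a part for $(K,x)$. Two options conflict if they use the same cell, or put the same color on joined cells of different cores. The conflict degree is at most $q+d_2$, and $d_3/2\ge\lceil q+d_2\rceil\mu$. Lemma~\ref{lem:tools}(c) places all missing colors.
\end{proof}

\section{Coloring the Cores}\label{sec:cores}

Coloring a clique by a permutation and correcting it by swaps goes back to \cite{MR14}, and parallel swaps are used in \cite{FHJM26}. Here both steps follow from Lemma~\ref{lem:tools}(c).

\begin{proof}[Proof of Lemma~\ref{lem:swap}]
The part of a defective cell consists of its permitted swaps. Two swaps conflict if they use the same partner, or give the same new color to joined cells of different cores. At most $\Delta^{0.99}$ swaps use a given partner. The two cells of a swap are joined to at most $4d_3$ cells of other cores. At most one swap gives a prescribed color to a prescribed cell, because colors within a core are distinct. The conflict degree is thus at most $r=\lceil2\Delta^{0.99}\rceil$, and $r\mu\le\Delta/2$.

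Apply Lemma~\ref{lem:tools}(c) and perform the chosen swaps. Colors within each core are merely permuted. Consider two joined colored nodes that are not cells of one core. If neither changed, then neither was defective, so they differ. If exactly one changed, they differ by the definition of a partner. If both changed, they differ because the swaps do not conflict.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cores}]
Only the given cells matter, since no other node has an ordinary color. Number the given cells of each core, and the ordinary colors, by $\mathbb Z_s$. The element $(K,a)$ stands for giving cell $i$ of $K$ the color $i+a$, for all $i$. The $s$ elements of a core form a part. Put $r=\lfloor s/\mu\rfloor$.

For elements $e,e'$ of different cores, let $m(e,e')$ count the joined pairs of cells to which they give equal colors. For fixed $e$, each joined pair is counted for exactly one $e'$, so $\sum_{e'}m(e,e')\le2d_3s$. Let $e$ and $e'$ conflict if $m(e,e')>3d_3\mu$. The conflict degree is at most $r$.

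For each $e$, use the weight $m(e,\cdot)$ restricted to the elements that do not conflict with $e$. For each core $K$ and color $x$, use the weight that gives an element $e'$ of another core the number of cells of $K$ joined to the cell that $e'$ colors $x$. All these weights have total at most $2d_3s$ and maximum at most $3d_3\mu$. The right side of \eqref{eq:weight} is therefore $O(\lambda d_3\mu)\le\Delta^{0.99}$.

Apply Lemma~\ref{lem:tools}(c), and call a cell defective if it is joined to a cell of the same color. By the first kind of weight, each core has at most $\Delta^{0.99}$ defective cells. By the second, for each color at most $\Delta^{0.99}$ cells of a core have an outside neighbor of that color. Each defective cell thus has at least $s-2\Delta^{0.99}-2d_3\ge\Delta/2$ partners among the given cells. Lemma~\ref{lem:swap} finishes the proof.
\end{proof}

\section{Sampling in Nearly Logarithmic Time}\label{sec:sampling}

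It remains to prove Lemma~\ref{lem:tools}. Let $H$ be a conflict graph on the elements. A \emph{test} is a family of disjoint independent sets of a common size $t\in\{1,2\}$, called its \emph{patterns}.

\begin{proposition}\label{prop:core}
Fix $\delta\in(0,1]$. Let $D\le n$ be sufficiently large, and put $\Lambda=D^{\delta/40}$. Suppose each element lies in at most $D$ tests and each test has $m$ patterns, where $D^\delta\le m\le D$. The following tasks are fast.
\begin{enumerate}[label=(\Roman*)]
\item If $t=1$ and $H$ has no edges, find a set containing between $1$ and $D^\delta$ elements of each test.
\item If $t=2$ and $H$ has degree at most $\Lambda-1$, find an independent set that includes a pattern of each test.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:tools}]
Let $D$ be a sufficiently large fixed power of $\Delta$.

For (a), take $S=E$ if $r<\lambda$. Otherwise replace each weight by its level sets $\{e:\omega(e)\ge i\}$, for $1\le i\le\max\omega$. Cut every given set and level set into blocks of size $r$, padding the last block with new private elements. Apply (I) with $D^\delta=\lambda$. Each such set $A$ receives between $\lfloor|A|/r\rfloor$ and $\lambda(|A|/r+1)$ elements. Summing over levels gives \eqref{eq:weight}.

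Part (b) is (II) with $D^\delta=\lambda^{100}$. For (c), apply (a) to the parts, with the given weights and the indicators of all conflict neighborhoods. Each part keeps at least $\mu$ elements, and the conflict degree drops to at most $2\lambda$. Pair each surviving element with a new isolated element, apply (b), and keep one element per part.
\end{proof}

The deterministic algorithms below prove slightly more than Proposition~\ref{prop:core}: they allow between $m/2$ and $m$ patterns per test, and achieve the upper bound $D^\delta/2$ in (I). The randomized algorithm will use this.

\subsection{Trials and Residual Instances}

Let $H$ have degree at most $w-1$. For a test $A$, let $N[A]$ consist of its elements and their $H$-neighbors. In the \emph{dependency graph} $\Gamma$, tests $A$ and $A'$ are adjacent if $N[A]\cap N[A']\ne\emptyset$. In all instances below, $\Gamma$ has degree at most $D^3$.

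Given a set $S$ of elements, a pattern is \emph{clean} if it lies in $S$ and has no $H$-neighbor in $S$. Given thresholds $a$ and $b$, which may depend on the test, $A$ is \emph{good} if it has at least $a$ clean patterns and $|N[A]\cap S|\le b$. Otherwise it is \emph{bad}.

Obtain $S_0$ from $S$ by deleting all elements that have an $H$-neighbor in $S$ or lie in $N[A]$ for a bad $A$. The \emph{residual instance} consists of the tests within $\Gamma$-distance two of a bad test, after removing the patterns that have an $H$-neighbor in $S_0$.

\begin{lemma}[Patching]\label{lem:patch}
Each residual test loses at most $wb$ patterns. From an independent set $S'$ that includes at least $a$ patterns of each residual test, one obtains in $O(1)$ rounds an independent set that includes at least $a$ patterns of every test. If $H$ has no edges and $S'$ has at most $b'$ elements in each residual test, the result has at most $b+b'$ elements in each test.
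\end{lemma}
\begin{proof}
Every test satisfies $|N[A]\cap S_0|\le b$, which gives the first claim. Add to $S_0$ the elements of $S'$ that lie in residual tests within distance one of a bad test. They have no $H$-neighbor in $S_0$, so the union is independent. Tests within distance one get their patterns from $S'$, and all other tests keep their clean patterns in $S_0$. Only tests within distance two receive new elements, which gives the last claim.
\end{proof}

\begin{lemma}[Random trial]\label{lem:trial}
Sample elements independently with probability $\rho\le1/(8w^2)$. For a test with between $g/2$ and $g$ patterns of size $t$, put $a=g\rho^t/(16w^2)$ and $b=4wg\rho$. Then $wb\le g/2$, and the test is bad with probability at most $2e^{-a/4}$.
\end{lemma}
\begin{proof}
Greedily choose at least $g/(4w^2)$ patterns with disjoint closed $H$-neighborhoods. They are clean independently, each with probability at least $\rho^t(1-2w\rho)\ge\rho^t/2$. So the expected number of clean ones is at least $2a$. Also $\E|N[A]\cap S|\le2wg\rho=b/2$. By Chernoff bounds, the test is bad with probability at most $e^{-a/4}+e^{-b/6}\le2e^{-a/4}$.
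\end{proof}

\subsection{Large Degrees}\label{sec:large}

Suppose $\Lambda\ge\log n$. Choose a power of two $\rho$ with $\Lambda^{10}\le m\rho^t<4\Lambda^{10}$. Then $\rho\le2\Lambda^{-15}$.

\begin{lemma}\label{lem:walk}
Suppose each test has between $m/4$ and $m$ patterns, and put $a=1$ and $b=2m\rho\Lambda^2$. In $O(\log D\cdot\log^*n)$ deterministic rounds, one can find a set $S$ for which at most a $D^{-11}$ fraction of the tests is bad.
\end{lemma}
\begin{proof}
Each element starts with the value $x_e=\rho$. In each of $T=\lceil300\log D\rceil$ steps, every value below $1$ is doubled or halved. At the end we output $S=\{e:x_e=1\}$. We derandomize the step in which values are doubled independently with probability $1/3$. Its increments $\xi_e$ satisfy $\E\xi_e=0$ and $|\xi_e|\le x_e$.

Write $x_p=\prod_{e\in p}x_e$ for a pattern $p$. For each test $A$ we track three polynomials,
\[
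\sum_{p\in A}x_p,\qquad \sum_{e\in N[A]}x_e,\qquad \Lambda^4+\sum_{p\in A}\ \sum_{e\in N_H(p)}x_px_e .
\]
Initially the first is at least $\Lambda^{10}/4$, the second lies between $\Lambda^{10}/4$ and $2m\rho\Lambda$, and the third lies between $\Lambda^4$ and $2\Lambda^4$. Each is multilinear of degree at most three, with every variable in at most $3\Lambda$ monomials.

Put $\eta=\delta/10^5$. A \emph{jump} of a tracked polynomial $f$ is a step that changes it by more than $\eta f$. Let $J_f$ count its jumps. Once $J_f\ge\eta T$, we call $f$ \emph{dead} and stop counting. Any step changes $f$ by a factor of at most $8$. So a live $f$ is within a factor $8^{\eta T}2^{2\eta T}\le\Lambda$ of its initial value, and in particular $f\ge\Lambda^3$.

Let $Y_A$ be the sum of $\sqrt{x_e}$ over the elements of $A$ with $x_e<1$. With $\Theta=4^{1/\eta}$, the potential after $i$ steps is
\[
\Phi_i=2^{-i}\sum_f\Theta^{J_f}+0.97^{-i}\sum_A\frac{Y_A}{2D}.
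\]
We show how to ensure $\Phi_{i+1}\le\Phi_i$. Primes denote values after the step. For a live $f$,
\begin{equation}\label{eq:jump}
\Theta^{J_f'}\le\Theta^{J_f}+\Theta^{J_f+1}\frac{(f'-f)^2}{\eta^2f^2}.
\end{equation}
Expand $f'-f=\sum_I\partial_If(x)\prod_{e\in I}\xi_e$, over nonempty sets $I$ of at most three elements. The terms are orthogonal. The term of $I$ is bounded by the sum of the monomials of $f$ that contain $I$. These bounds are at most $3\Lambda$ each and at most $7f$ in total. Hence $\E(f'-f)^2\le21\Lambda f$. Moreover, $(f'-f)^2$ is a sum of terms in at most six variables, whose bounds total at most $49f^2$. For $x_e<1$, we also have $\E\sqrt{x_e'}=\frac{2\sqrt2}3\sqrt{x_e}<0.95\sqrt{x_e}$.

Substitute \eqref{eq:jump} into $\Phi_{i+1}$, and apply Lemma~\ref{lem:round} to the non-constant terms with a small constant $\varepsilon$. For large $D$ we have $\Theta\eta^{-2}(21\Lambda^{-2}+49\varepsilon)\le1$ and $0.95+\sqrt2\,\varepsilon\le0.97$. This gives $\Phi_{i+1}\le\Phi_i$ in $O(\log^*n)$ rounds.

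Initially the potential is at most four times the number of tests. A test that ends with a dead polynomial or with $Y_A\ge1$ contributes at least $D^{12}/2$ to $\Phi_T$. Such tests therefore form at most a $D^{-11}$ fraction. Consider any other test. Its patterns not contained in $S$ contribute less than $1$ to the first polynomial, so $S$ includes at least $\Lambda^9/4-1$ patterns. By the third polynomial, at most $2\Lambda^5$ of them are not clean. By the second, $|N[A]\cap S|\le b$. So the test is good.
\end{proof}

Apply Lemma~\ref{lem:walk}, recurse on the residual instance, and combine the results by Lemma~\ref{lem:patch}. A ball of radius two in $\Gamma$ has at most $D^7$ tests, so each level divides the number of tests by at least $D$. The depth is at most $1+\log_Dn\le\Lambda$. Over all levels a test loses at most $\Lambda^2b\le m/4$ patterns, so Lemma~\ref{lem:walk} remains applicable. In (I), each test receives at most $\Lambda b\le8\Lambda^{13}\le D^\delta/2$ elements. The total time is $O(\log n\cdot\log^*n)$.

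\subsection{Small Degrees}

Now suppose $\Lambda<\log n$, so that $\log D=O(\log\log n)$. We can no longer afford a deep recursion. Instead, we choose the first trial so that the residual instance is easy.

Consider bits with labels in $[Q]$, where $Q\ge2$. A \emph{witness} $W$ prescribes the values of $|W|\le B$ bits with distinct labels. In one \emph{step}, bits that occur in a common witness may communicate.

\begin{lemma}\label{lem:witness}
Let $0<\varepsilon\le1$. If $\sum_W2^{-|W|}<2^{-\varepsilon B}$, then an assignment that agrees with no witness can be found deterministically in $B\cdot\poly(\varepsilon^{-1}\log Q)$ steps.
\end{lemma}
\begin{proof}
Let $\nu$ be the least odd integer with $\sqrt\nu\ge18\varepsilon^{-1}\log Q$. Each bit will be the majority of $\nu$ coins. Given maps $h_1,\dots,h_\nu:[Q]\to[B\nu]$, coin $i$ of a bit with label $\phi$ is fixed at time $(i,h_i(\phi))$. There are $B\nu^2$ times.

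In a set of labels, the pair $(\phi,i)$ \emph{clashes} if a smaller label of the set has the same value under $h_i$. For random maps and a set of at most $B$ labels, the number of clashes is dominated by a binomial variable of mean $B$. It exceeds $6B\log Q$ with probability at most $Q^{-6B}$. There are at most $(Q+1)^B$ such sets, so we can fix maps for which none has more than $6B\log Q$ clashes.

For a witness $W$, take clashes with respect to its labels. Let $\mathcal E_W$ be the event that every bit of $W$ would take its prescribed value if its clashing coins were set to that value. Agreement with $W$ implies $\mathcal E_W$. For fair coins, a bit with $j$ clashes meets its condition with probability at most $1/2+j/\sqrt\nu$. Hence
\[
\Pr[\mathcal E_W]\le2^{-|W|}\exp\bigl(12B\log Q/\sqrt\nu\bigr)\le2^{-|W|+\varepsilon B},
\]
and these probabilities sum to less than one.

The event $\mathcal E_W$ depends only on non-clashing coins, and at most one of those is fixed at any time. So coins fixed simultaneously affect disjoint sets of events. Each takes a value that does not increase the total conditional probability of its events. At the end, no $\mathcal E_W$ holds.
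\end{proof}

\begin{lemma}[Thinning]\label{lem:thin}
Let $H$ have degree at most $w-1$, and let $\rho\le1/(8w^2)$ be a power of two with $1/\rho\le\poly(\log D)$. Put $g=\lceil1600w^2\rho^{-2}\log D\rceil$. Suppose each element lies in at most $2D$ tests, and each test has at least $g$ patterns; the pattern size may vary between tests. In $\Ot(\log n)$ deterministic rounds, one can find an independent set $S$ with the following properties for each test with $m'$ patterns of size $t$. It includes at least $m'\rho^t/(32w^2)$ of the patterns, and if $w=1$, it contains at most $16\rho m'$ elements of the test.
\end{lemma}
\begin{proof}
Cut each test into blocks of $g$ patterns, padding the last with new private elements, and treat the blocks as the tests. Take $a$ and $b$ from Lemma~\ref{lem:trial}. It suffices to include $a$ patterns of each block and, if $w=1$, at most $2b$ of its elements.

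Give each element $\log(1/\rho)$ bits, and sample it if all are zero. Since $a\ge100\log D$, uniform bits make a block bad with probability at most $D^{-30}$. This event depends on at most $\beta=\poly(\log D)$ bits.

Put $N=\lceil\log n\rceil$ and $n_1=ND^{10}$. Let $n_2=O(n_1^2)$ be the number of colors that (F1) uses for degree $n_1$. Let $\tau$ be the running time of (F3) for $n_2$ events, and put $R=2\tau+4$. Thus $R=\poly(\log\log n)$.

Consider an $N$-chain of $\Gamma$ that lies in a ball of radius $R+2$. Each assignment to the bits of its blocks that makes all of them bad is a witness. The blocks of a chain depend on disjoint bits, so Lemma~\ref{lem:chain} gives
\[
\sum_W2^{-|W|}\le nD^{23N}D^{-30N}<2^{-N}.
\]
A bit shares witnesses with at most $D^{O(R)}$ other bits, so (F1) provides labels with $\log Q=O(R\log D)$. Apply Lemma~\ref{lem:witness} with $B=N\beta$ and $\varepsilon=1/\beta$. Each step takes $O(R)$ rounds, for a total of $\Ot(\log n)$.

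Let $\Gamma'$ be the subgraph of $\Gamma$ on the residual blocks of the resulting sample. By Lemma~\ref{lem:chain}, every radius-$R$ ball of $\Gamma'$ has fewer than $n_1$ blocks. Residual blocks retain at least $g/2$ patterns. By Lemma~\ref{lem:trial}, making all of them good with a fresh sample is an LLL instance to which (F3) applies.

We solve it by understating its size, as in \cite{CKP19}. Color the $R$-th power of $\Gamma'$ with $n_2$ colors by (F1), and run (F3) with these colors as identifiers and with size bound $n_2$. Each ball of radius $\tau+2$ induces a legal instance, in which the center and its neighbors have the same views as in the whole instance. Their outputs are therefore consistent and avoid the event of the center. Finally, delete from the solution all elements with an $H$-neighbor in it, and apply Lemma~\ref{lem:patch}.
\end{proof}

We now solve both tasks with $O(\log D)$ thinnings. Fix a constant power of two $\rho_0\le2^{-18/\delta}$, and let $g_0=O(\log D)$ be the value of $g$ for $w=1$ and $\rho=\rho_0$.

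\paragraph{Task (I).}
Thin repeatedly with $w=1$ and $\rho=\rho_0$. After $j$ thinnings, every test has between $(m/2)(\rho_0/32)^j$ and $m(16\rho_0)^j$ elements. Stop when the lower bound first drops below $g_0$. It is then still at least $1$, so $j\le(\delta/18)\log D$. The upper bound is at most $2g_0\cdot2^{9j}\le2g_0D^{\delta/2}\le D^\delta/2$.

\paragraph{Task (II).}
First ignore the conflicts. Thin repeatedly with $w=1$ and $\rho=\rho_0$, each time adding every current $H$-neighborhood of size at least $g_0$ as a test with $t=1$. Stop after $j$ thinnings, where $j$ is least with $(16\rho_0)^j\Lambda\le1$. The conflict degree is now at most $g_0$. Since $\rho_0^2/32\ge(16\rho_0)^5$, every original test retains at least $(m/2)(16\rho_0/\Lambda)^5\ge\Lambda^{34}$ patterns. Thin once more, now respecting the conflicts, with $w=g_0+1$ and $\rho=\Theta(w^{-2})$. The result is independent and includes a pattern of each test.

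\subsection{The Randomized Algorithm}

Sample each element with the probability $\rho$ of Section~\ref{sec:large}. Apply Lemma~\ref{lem:trial} with $g=m$, taking $w=1$ in (I) and $w=\Lambda$ in (II). Each test is bad with probability at most $2\exp(-\Lambda^8/64)\le D^{-30}$. If $\Lambda\ge\log n$, then w.h.p.\ no test is bad, and $S_0$ is a solution.

Otherwise $D\le\poly(\log n)$. The tests of a chain are bad independently. By Lemma~\ref{lem:chain} with $N=\Theta(\log n)$, all components of the residual instance have size $\poly(\log n)$ w.h.p. Residual tests retain at least $m/2$ patterns, so the deterministic algorithm solves all components in $\Ot(\log\log n)$ rounds. Combine the results by Lemma~\ref{lem:patch}. In (I), each test receives at most $16\Lambda^{10}+D^\delta/2\le D^\delta$ elements. This completes the proof of Proposition~\ref{prop:core}. \qed

\end{document}
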